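\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand\bR{\mathbb{R}}
\newcommand\bT{\mathbb{T}}
\newcommand\cF{\mathcal{F}}
\newcommand\cG{\mathcal{G}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\begin{document}

\title[Strong solutions on trees and random colorings]
{On strong solutions of It\^o's equations on trees and random
colorings as factors of i.i.d.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the uniform proper $q$-coloring of the $d$-regular tree
is a factor of i.i.d.\ if $q$ is large and $d\le q(\ln q-3\ln\ln q)$.
This range is optimal to first order. The hard-core measure is shown to
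be a factor of i.i.d.\ for every $d$ and every fugacity below $e^{2}$,
which again reaches the optimal density as $d\to\infty$. We also show
that, in the same range of $d$ and $q$, a local algorithm samples
colorings of random regular graphs with arbitrarily small error in the
normalized Wasserstein distance. The factors are strong solutions of an
infinite system of It\^o equations, obtained by estimating their Wiener
chaos expansions.
\end{abstract}

\maketitle

\section{Introduction}

Let $\bT$ be the regular tree of degree $d\ge3$ with a marked vertex
$o$. Let $S$ be a finite set and let $p(a,b)$ be a transition matrix on
$S$, reversible with respect to a positive probability vector $\nu$.
Draw $X_{o}$ from $\nu$. Then, moving away from $o$, draw the state
$X_{v}$ of each child $v$ of a vertex $u$ from $p(X_{u},\cdot)$,
conditionally independently. The law of the chain $X=(X_{v})$ is
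invariant under the automorphisms of $\bT$.

Two such chains will concern us. The \emph{uniform $q$-coloring} has
$$
S=\{1,\dots,q\},\qquad p(a,b)=I_{a\ne b}/(q-1).
$$
The \emph{hard-core measure} with fugacity $\lambda>0$ has $S=\{0,1\}$,
$$
p(1,0)=1,\qquad p(0,1)=r/(1+r),\qquad\text{where}\quad
r(1+r)^{d-1}=\lambda .
$$
It is a random independent set of density $r/(1+2r)$.

One calls $X$ a \emph{factor of i.i.d.} if it has the law of $\Phi(U)$,
where the $U_{v}$, $v\in\bT$, are i.i.d.\ and $\Phi$ is a measurable map
commuting with the automorphisms. Such maps describe what local
randomized algorithms can produce. Deciding which chains are factors is
a basic problem of this theory; see R.~Lyons \cite{Ly}. We find the
threshold for both chains above, to first order in large degree.

Chains with weak dependence are factors; see \'A.~Backhausz and
B.~Szegedy \cite{BS}. Conditions of that kind make the Gibbs measure
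unique, which requires $q\ge d+1$ for colorings (J.~Jonasson \cite{Jo})
and $\lambda=O(1/d)$ for the hard-core model. In the other direction,
M.~Rahman and B.~Vir\'ag \cite{RV} proved that an independent set which
is a factor of i.i.d.\ has density at most $(1+o(1))(\ln d)/d$. Hence,
for $\varepsilon>0$ and large $q$, no proper $q$-coloring is a factor
if $d\ge(1+\varepsilon)q\ln q$. The value $q\ln q$ is also the
reconstruction threshold (A.~Sly \cite{Sl}; N.~Bhatnagar, J.~Vera,
E.~Vigoda, and D.~Weitz \cite{BVVW}) and the point where the colorings
of a random graph shatter (D.~Achlioptas and A.~Coja-Oghlan \cite{AC}).
Below it greedy algorithms find \emph{some} coloring. The question is
whether a local rule can produce the \emph{uniform} one.

The work closest to ours is that of D.~Nam, A.~Sly, and L.~Zhang
\cite{NSZ}. They realized the free Ising model with coupling $J$ as a
strong solution of an infinite system of It\^o equations, for large $d$
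and $\tanh J\le c/\sqrt{d-1}$, which goes well beyond uniqueness. The
idea of looking for a factor among strong solutions is theirs. Their
system is a form of the stochastic localization of R.~Eldan \cite{El}.

Sampling on finite graphs shows a similar gap. The algorithms of
C.~Efthymiou \cite{Ef} for sparse random graphs and of Z.~Chen, K.~Liu,
N.~Mani, and A.~Moitra \cite{CLMM} for graphs of large girth need more
than $d$ colors. For the hard-core model on random regular graphs,
\cite{CCCYZ} reaches $\lambda$ of order $d^{-1/2}$. These papers control
the total variation distance. We use the weaker Wasserstein distance, as
A.~El Alaoui, A.~Montanari, and M.~Sellke \cite{EMS} do for the
Sherrington--Kirkpatrick model. This account of factors and sampling is
based on work that appeared before 2026.

The method comes from N.~V.~Krylov's paper \cite{Kr} on equations with
drift in $L_{d}$, which builds on \cite{VK}. There a functional of a
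weak solution is expanded in Wiener chaos, and the solution is strong
exactly when the remainder tends to zero. To see that it does, one
differentiates the series and bounds the result by a second moment of
the linearized flow, uniformly over smooth approximations. Two solutions
are never compared. This matters on a tree: comparing solutions leads to
sums of absolute values of covariances, which diverge beyond uniqueness,
while the chaos bound only involves sums of their squares. Our version
of the criterion is also related to the compactness theorem of
\cite{DMN}, applied to strong solutions in \cite{MP} and, recently, in
\cite{LZ}.

Two further ingredients are needed. First, we run the It\^o system on
only a sparse random set of vertices at a time. This is a smoothed form
of the decimation procedure of \cite{MRS}. Second, the covariance
operators that drive the linearized flow are unbounded, because of
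exceptional vertices. We show that they grow at most linearly in a
random distance that ignores those vertices, and this suffices on short
time intervals.

As an example, the hard-core measure with $\lambda=1$, that is, the
uniform independent set, turns out to be a factor for every $d$,
although the Gibbs measure is unique only for $d\le5$.

Our notation is as follows. We write $|v|$ for the distance from $v$ to
$o$ and $B_{R}=\{v:|v|\le R\}$, $R\ge1$. Children and ancestors are
defined relative to $o$. A subtree is a connected set of vertices. We
identify $S$ with the standard basis of $\bR^{S}$, so that
$X^{a}_{v}=I_{X_{v}=a}$. Euclidean scalar products and norms are denoted
by $(\cdot,\cdot)$ and $|\cdot|$; for a set, $|\cdot|$ is its
cardinality. All $\sigma$-fields are completed. Constants $N$ may change
from line to line and never depend on $R$.

\section{Main results}

\begin{theorem}\label{T1}
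There is $q_{0}$ such that, for $q\ge q_{0}$ and
\begin{equation}\label{range}
3\le d\le q(\ln q-3\ln\ln q),
\end{equation}
the uniform $q$-coloring of $\bT$ is a factor of i.i.d.
\end{theorem}

\begin{theorem}\label{T2}
For every $d\ge3$ and $0<\lambda<e^{2}$, the hard-core measure on $\bT$
is a factor of i.i.d.
\end{theorem}

Let $G_{n}$ be possibly random $d$-regular graphs on $n$ vertices. Given
$G_{n}$, let $X^{n}$ be a uniform proper $q$-coloring of $G_{n}$ or, in
the hard-core case, an independent set chosen with probability
proportional to $\lambda^{\text{size}}$. We say that $(G_{n},X^{n})$
\emph{converges locally} to $(\bT,X)$ if, for each $R$, the ball of
radius $R$ about a uniform vertex, together with its states, converges
in law to $(B_{R},X)$. A \emph{local rule} gives the vertices i.i.d.\
labels and computes the state of each vertex from the isomorphism class
of the labeled ball of a fixed radius about it.

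\begin{theorem}\label{T3}
(i) Let the parameters be as in Theorem \ref{T1} or Theorem \ref{T2}.
For each $\varepsilon>0$ there is a local rule with the following
property. If $(G_{n},X^{n})$ converges locally to $(\bT,X)$, then the
output $\hat X^{n}$ of the rule can be coupled with $X^{n}$,
conditionally on $G_{n}$, so that
$$
\limsup_{n\to\infty}\ n^{-1}E\,|\{v:\hat X^{n}_{v}\ne X^{n}_{v}\}|
\le\varepsilon .
$$

(ii) For colorings, with the parameters of Theorem \ref{T1}, this
applies to the uniformly random $d$-regular graph as $n\to\infty$ along
multiples of $2q$. (This graph is $q$-colorable with probability tending
to one, and we condition on that event.)
\end{theorem}

\begin{remark}
By the theorem of \cite{RV} quoted above, the right-hand side of
\eqref{range} cannot be replaced with $(1+\varepsilon)q\ln q$. For fixed
$\lambda$ the hard-core measure has density $(1+o(1))(\ln d)/d$, so
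Theorem \ref{T2} attains the bound of \cite{RV} as well. We do not
locate the lower-order terms of either threshold. In Theorem \ref{T3}
the output is close to an exact sample, but it need not itself satisfy
all the constraints, and we give no bound on the radius of the rule.
\end{remark}

Section \ref{S3} introduces the It\^o system and reduces the problem to
its strong solvability. The chaos criterion is derived in Section
\ref{S4}. Section \ref{S5} contains the estimates on finite balls and a
sufficient condition for a general chain to be a factor. Sections
\ref{S6}, \ref{S7}, and \ref{S8} contain the proofs of the three
theorems.

\section{An It\^o system related to the chain}\label{S3}

Here $X$ is any of the chains described at the start of the
introduction. Fix an integer $m\ge1$. For $v\in\bT$ take $\ell_{v}$
uniform on $\{1,\dots,m\}$ and an $\bR^{S}$-valued Wiener process
$\zeta^{v}$, all independent of each other and of $X$. Set
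$$
y^{v}_{t}=tX_{v}+\zeta^{v}_{t},\qquad t\ge0,
$$
so that $X_{v}=\lim_{t\to\infty}y^{v}_{t}/t$.

We observe these processes in $m$ rounds. In round $j$ a vertex $v$ is
\emph{revealed} if $\ell_{v}<j$, \emph{active} if $\ell_{v}=j$, and
\emph{untouched} if $\ell_{v}>j$. The observation at $v$ at time $t$ of
this round consists of $\ell_{v}$ and, in addition, the whole path
$y^{v}$ if $v$ is revealed, or the path on $[0,t]$ if $v$ is active. Let
$\cF_{t}$ be generated by all these observations and $\cF^{R}_{t}$ by
those made in $B_{R}$. The index $j$ is suppressed.

Let $\pi_{t}$ be the conditional law of $(X_{v})_{v\in B_{R}}$ given
$\cF^{R}_{t}$. Then $\pi_{0}$ is the law of the chain conditioned on the
revealed states in $B_{R}$. Since $|X_{v}|=1$, Bayes' formula reads
\begin{equation}\label{bayes}
\pi_{t}(x)\propto\pi_{0}(x)\exp\sum_{v\in B_{R}\text{ active}}
(y^{v}_{t},x_{v}).
\end{equation}
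In particular, $\pi_{t}$ is a product of nonnegative vertex and edge
weights. We call such laws \emph{Markov fields}. Under a Markov field,
conditioning on the states in any set of vertices makes the components
of its complement independent.

For active $v$, define $w^{v}$ and, if $v\in B_{R}$, also $w^{R,v}$ by
\begin{equation}\label{system}
y^{v}_{t}=\int_{0}^{t}E(X_{v}\mid\cF_{r})\,dr+w^{v}_{t}
=\int_{0}^{t}E(X_{v}\mid\cF^{R}_{r})\,dr+w^{R,v}_{t}.
\end{equation}
The second integrand is given by \eqref{bayes}. For the first we take
its coordinatewise lower limit as $R\to\infty$, which is a progressively
measurable version by martingale convergence. Each vertex is active in
exactly one round, so $w^{v}$ is defined for all $v$.

Write $y_{t}$ for the vector of the $y^{v}_{t}$ with $v\in B_{R}$
active. By \eqref{bayes}, the second equation in \eqref{system} has the
form
\begin{equation}\label{finite}
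dy_{t}=b(y_{t})\,dt+dw^{R}_{t},
\end{equation}
where $b$ is an $\cF^{R}_{0}$-measurable smooth function with bounded
derivatives. Let $C_{t}$ be the covariance matrix of
$(X^{a}_{v})_{v\in B_{R},a\in S}$ under $\pi_{t}$ and let $Q$ be the
projection on the active coordinates. Differentiating \eqref{bayes}
shows that $Db(y_{t})=QC_{t}Q$.

\begin{lemma}\label{reduction}
(i) Given $\cF_{s}$, the processes $w^{v}_{s+\cdot}-w^{v}_{s}$, $v$
active, are independent Wiener processes. The same is true of $w^{R}$
given $\cF^{R}_{s}$.

(ii) The pairs $U_{v}=(\ell_{v},w^{v})$, $v\in\bT$, are i.i.d.

(iii) Suppose there is $\delta>0$ such that, in every round $j$ and for
all $0\le s<t\le s+\delta$, the variable $y^{o}_{t}I_{\ell_{o}=j}$ is
$\cF_{s}\vee\sigma(U)$-measurable. Then $X=\Phi(U)$ (a.s.) for a
measurable $\Phi$ commuting with the automorphisms.
\end{lemma}

Proof. On $\{\ell_{v}=j\}$ we have
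$E(y^{v}_{t}-y^{v}_{s}\mid\cF_{s})=(t-s)E(X_{v}\mid\cF_{s})$. Hence the
active $w^{v}$ are continuous $\cF_{t}$-martingales with the same
brackets as the $\zeta^{v}$, and L\'evy's theorem applies. The argument
for $w^{R}$ is identical. This proves (i). The field $\cF_{0}$ of round
$j$ contains all $\ell_{v}$ and all $w^{v}$ from earlier rounds, so (ii)
follows from (i) by induction on $j$.

The joint law of $(X,y,U)$ is invariant under automorphisms, since
$\cF_{t}$ is defined without reference to $o$. The hypothesis of (iii)
therefore holds at every vertex, and
$\cF_{s+\delta}\subset\cF_{s}\vee\sigma(U)$. In the first round
$\cF_{0}\subset\sigma(U)$, and $\cF_{\infty}$ of each round is $\cF_{0}$
of the next. Thus $X_{o}=\phi(U)$ (a.s.) for some Borel $\phi$. Average
$\phi$ over the compact group of automorphisms fixing $o$, and replace
the result with a fixed state whenever it is not in $S$. This changes
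$\phi$ on a null set and makes it invariant under that group.
Transporting $\phi$ to the other vertices defines $\Phi$. \qed

\section{A criterion for strong solutions}\label{S4}

Fix a round $j$, times $s<t\le s+1$, and $a_{0}\in S$. Put
$$
F=y^{o,a_{0}}_{t}I_{\ell_{o}=j}.
$$
Let $e_{k}$, $k\ge0$, be the orthonormal basis of $L_{2}(s,t)$
consisting of multiples of $\cos(\pi k(r-s)/(t-s))$. For an index
$i=(v,a,k)$ with active $v$ set
$$
\xi_{i}=\int_{s}^{t}e_{k}(r)\,dw^{v,a}_{r}.
$$
For a finitely supported family $\gamma=(\gamma_{i})$ of nonnegative
integers, let $H_{\gamma}$ be the product of the normalized Hermite
polynomials of degrees $\gamma_{i}$ in the $\xi_{i}$. We put
$H_{\gamma}=0$ if $\gamma$ involves a vertex that is not active. Define
$$
c_{\gamma}=E(FH_{\gamma}\mid\cF_{s}),\qquad
\|\gamma\|=\sum_{i=(v,a,k)}(1+|v|+k)\gamma_{i}.
$$
For each $n$ there are only finitely many $\gamma$ with
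$\|\gamma\|\le n$. Define $\xi^{R}_{i}$, $H^{R}_{\gamma}$,
$c^{R}_{\gamma}$ in the same way from $w^{R}$ and $\cF^{R}_{s}$, with
$H^{R}_{\gamma}=0$ if $\gamma$ involves a vertex outside $B_{R}$.

Equation \eqref{finite} has a Lipschitz drift. So, conditionally on
$\cF^{R}_{s}$, the variable $F$ is a square integrable functional of the
increments of $w^{R}$, and
\begin{equation}\label{chaosR}
F=\sum_{\gamma}c^{R}_{\gamma}H^{R}_{\gamma}.
\end{equation}
The left-hand side does not depend on $R$. We need to know that no part
of the series is lost as $R\to\infty$.

Let $z_{r}=(z^{v}_{r})_{v\in B_{R}}$ solve the adjoint linearized
equation
\begin{equation}\label{adjoint}
\dot z_{r}=-QC_{r}Qz_{r},\quad s\le r\le t,\qquad
z^{v,a}_{t}=I_{v=o,\ a=a_{0},\ \ell_{o}=j}.
\end{equation}

\begin{theorem}\label{criterion}
Suppose that
\begin{equation}\label{moment}
M:=\sup_{R}E\int_{s}^{t}\Big(\sum_{v}(1+|v|)|z^{v}_{r}|^{2}
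+|\dot z_{r}|^{2}\Big)\,dr<\infty .
\end{equation}
Then for every $n\ge1$
\begin{equation}\label{remainder}
E\Big|F-\sum_{\|\gamma\|\le n}c_{\gamma}H_{\gamma}\Big|^{2}\le M/n .
\end{equation}
In particular, $F$ is $\cF_{s}\vee\sigma(U)$-measurable.
\end{theorem}

Proof. Condition on $\cF^{R}_{s}$. By variation of constants in
\eqref{finite}, the Malliavin derivative of $F$ at time $r$ is $z_{r}$.
Thus the derivative of $F$ with respect to $\xi^{R}_{i}$, $i=(v,a,k)$,
is $\int_{s}^{t}e_{k}z^{v,a}\,dr$. Differentiating \eqref{chaosR} and
using Parseval's identity, we get
$$
\sum_{\gamma}\gamma_{i}E(c^{R}_{\gamma})^{2}
=E\Big(\int_{s}^{t}e_{k}(r)z^{v,a}_{r}\,dr\Big)^{2}.
$$
For $f\in C^{1}[s,t]$, integration by parts and Bessel's inequality for
the sine system give
$\sum_{k}k^{2}(\int e_{k}f\,dr)^{2}\le\int\dot f^{2}\,dr$. Multiply the
last display by $1+|v|+k$ and sum over $i$. This yields
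$\sum_{\gamma}\|\gamma\|E(c^{R}_{\gamma})^{2}\le M$, whence
\begin{equation}\label{remainderR}
E\Big|F-\sum_{\|\gamma\|\le n}c^{R}_{\gamma}H^{R}_{\gamma}\Big|^{2}
\le M/n .
\end{equation}

By \eqref{system} and martingale convergence, $\xi^{R}_{i}-\xi_{i}$ is
bounded and tends to zero in probability. Hence
$H^{R}_{\gamma}\to H_{\gamma}$ in $L_{4}$. Since $F\in L_{4}$ and
$\cF^{R}_{s}\uparrow\cF_{s}$, we also have
$c^{R}_{\gamma}\to c_{\gamma}$ in $L_{2}$. The sum in \eqref{remainderR}
runs over a fixed finite set, so Fatou's lemma gives \eqref{remainder}.
\qed

\section{Some estimates in the case of finite trees}\label{S5}

Let $\pi$ be a Markov field on $B_{R}$ with covariance matrix $C$. Up to
the end of the proof of Lemma \ref{covariance}, expectations and
variances refer to $\pi$. For $u\in B_{R}$ let $g_{u}(\pi)$ be the least
$g\ge0$ such that
\begin{equation}\label{g}
\sum_{v\text{ child of }u}\Var E\big(f(X_{u})\mid X_{v}\big)
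\le g\Var f(X_{u})\qquad\text{for all }f .
\end{equation}
Only children in $B_{R}$ are counted, so $g_{u}=0$ if $|u|=R$. Also
$g_{u}=0$ if $X_{u}$ is constant. Passing to the adjoint operator, we
obtain
\begin{equation}\label{gdual}
\Var\sum_{v\text{ child of }u}E\big(f_{v}(X_{v})\mid X_{u}\big)
\le g_{u}(\pi)\sum_{v\text{ child of }u}\Var f_{v}(X_{v}).
\end{equation}

Fix $\theta\in(0,1)$ and let $A\ge2$ be the least integer with
\begin{equation}\label{A}
\theta^{1-A}\ge d+1 .
\end{equation}
Take a set $\Gamma\subset B_{R}$ containing $o$. It will hold the
exceptional vertices. Let $D(v)$ be the number of strict ancestors of
$v$ that are not in $\Gamma$. Let $\Pi_{k}$ be the projection on the
coordinates $(v,a)$ with $D(v)=k$. Finally, set
$$
K=\max_{\tau}\big(A|\tau\cap\Gamma|-|\tau|\big)\ge1,
$$
where $\tau$ runs over the subtrees of $B_{R}$ containing $o$. Taking
for $\tau$ the strict ancestors of $v$ gives $(A-1)|v|\le K+AD(v)$, so
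\begin{equation}\label{distance}
|v|\le K+2D(v).
\end{equation}

The point of the next lemma is that its bound is linear in $K$, although
nothing is assumed at the vertices of $\Gamma$.

\begin{lemma}\label{covariance}
If $g_{u}(\pi)\le\theta^{3}$ for all $u\notin\Gamma$, then
$$
\|\Pi_{k}C\Pi_{l}\|\le N(K+k\wedge l)\,\theta^{|k-l|},\qquad k,l\ge0,
$$
where $\|\cdot\|$ is the operator norm and $N=N(d,\theta)$.
\end{lemma}

Proof. Starting from the leaves, define
$$
K_{u}=\Big(AI_{u\in\Gamma}-1+\sum_{v\text{ child of }u}K_{v}\Big)_{+}.
$$
This is the positive part of the maximum of $A|\tau\cap\Gamma|-|\tau|$
over the subtrees whose vertex nearest to $o$ is $u$. Joining such a
subtree to $o$ and using \eqref{distance}, we see that
\begin{equation}\label{Ku}
K_{u}\le K+|u|\le2K+2D(u).
\end{equation}

Let $\Psi(x)=\theta^{-x}$ on $[0,A]$, and continue $\Psi$ by its tangent
line for $x>A$. Then $\Psi$ is convex and increasing, $\Psi(0)=1$,
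$\Psi(x)\le N(1+x)$, and $\theta\Psi(x+1)\le\Psi(x)$. Consequently
\begin{equation}\label{good}
\theta\Psi(K_{v})\le\Psi(K_{u})\qquad\text{if $v$ is a child of $u$}.
\end{equation}
The function $\Psi-1$ is superadditive, and $\Psi(A-1)-1\ge d$ by
\eqref{A}. Hence, with sums over the at most $d$ children of $u$,
\begin{equation}\label{bad}
1+\sum_{v}\Psi(K_{v})\le d+\Psi\Big(\sum_{v}K_{v}\Big)\le\Psi(K_{u})
\qquad\text{if }u\in\Gamma .
\end{equation}

Take a vector $z=\Pi_{k}z$ and put $Z=\sum_{v}(z^{v},X_{v})$. Denote by
$Z_{u}$ and $|z|^{2}_{u}$ the parts of $Z$ and $|z|^{2}$ contributed by
$u$ and its descendants. Let $\cG_{i}=\sigma(X_{v}:D(v)\le i)$, with
$\cG_{-1}$ trivial, and set $Y_{u}=E(Z_{u}\mid\cG_{D(u)})$. By the
Markov property, $Y_{u}$ depends only on the states of $u$ and its
descendants. We claim that
\begin{equation}\label{induction}
\Var Y_{u}\le\Psi(K_{u})\,\theta^{2(k-D(u))}|z|^{2}_{u}
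\qquad\text{if }D(u)\le k .
\end{equation}
We use induction from the leaves, noting that
$\Var(z^{u},X_{u})\le|z^{u}|^{2}$ and that $z^{u}=0$ unless $D(u)=k$.

If $u\in\Gamma$, its children have the same value of $D$, and
$Y_{u}=(z^{u},X_{u})+\sum_{v}Y_{v}$. The triangle and Cauchy--Schwarz
inequalities give
$$
\Var Y_{u}\le\Big(1+\sum_{v}\Psi(K_{v})\Big)
\theta^{2(k-D(u))}|z|^{2}_{u},
$$
and we apply \eqref{bad}. If $u\notin\Gamma$ and $D(u)=k$, then
$Y_{u}=(z^{u},X_{u})$ and \eqref{induction} is clear. If
$u\notin\Gamma$ and $D(u)<k$, then $D(v)=D(u)+1$ for the children $v$,
and the Markov property gives
$$
Y_{u}=\sum_{v}E\big(E(Y_{v}\mid X_{v})\mid X_{u}\big).
$$
By \eqref{gdual}, $\Var Y_{u}\le\theta^{3}\sum_{v}\Var Y_{v}$. Now the
induction hypothesis and \eqref{good} yield \eqref{induction}.

For $0\le i\le k$ let $\Delta_{i}=E(Z\mid\cG_{i})-E(Z\mid\cG_{i-1})$.
Each component of $\{v:D(v)\ge i\}$ consists of a vertex $u$ with
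$D(u)=i$ and all its descendants. The variable $E(Z\mid\cG_{i})$ is the
sum of $Y_{u}$ over these $u$, and the summands are independent given
$\cG_{i-1}$. Therefore, by \eqref{induction} and \eqref{Ku},
$$
E\Delta_{i}^{2}\le\sum_{u}\Var Y_{u}
\le N(K+i)\theta^{2(k-i)}|z|^{2}.
$$
Do the same for a vector $z'=\Pi_{l}z'$. Since martingale differences
are orthogonal,
$$
|(z,Cz')|=\Big|\sum_{i\le k\wedge l}E\Delta_{i}\Delta'_{i}\Big|
\le N|z|\,|z'|\sum_{i\le k\wedge l}(K+i)\theta^{k+l-2i}.
$$
Summing the geometric series completes the proof. \qed

We now apply this to \eqref{adjoint}. The linear growth is absorbed by
an exponential weight that varies in time, as in the classical
Ovsyannikov argument.

\begin{lemma}\label{flow}
There are $\delta\in(0,1]$ and $N$, depending only on $d,\theta$, with
the following property. If $t-s\le\delta$ and
$g_{u}(\pi_{r})\le\theta^{3}$ for all $u\notin\Gamma$ and $r\in[s,t]$,
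then the solution of \eqref{adjoint} satisfies
$$
\sum_{v}(1+|v|)|z^{v}_{r}|^{2}+|\dot z_{r}|^{2}\le Ne^{K},
\qquad s\le r\le t .
$$
\end{lemma}

Proof. Put $\kappa_{0}=-(1/2)\ln\theta$ and
$\|z\|_{\kappa}=\sum_{k}e^{\kappa k}|\Pi_{k}z|$. The projections $Q$ and
$\Pi_{k}$ commute. So Lemma \ref{covariance} gives
$N_{1}=N_{1}(d,\theta)\ge1$ such that
\begin{equation}\label{weighted}
\|\dot z_{r}\|_{\kappa}\le N_{1}\sum_{l}(K+l)e^{\kappa l}|\Pi_{l}z_{r}|,
\qquad0\le\kappa\le\kappa_{0}.
\end{equation}
Define $\delta$ by $N_{1}\delta=\min(\kappa_{0}/2,1/4)$, and set
$$
\kappa(r)=\kappa_{0}-N_{1}(t-r),\qquad
\varphi(r)=\|z_{r}\|_{\kappa(r)}.
$$
The function $\varphi$ is Lipschitz. For almost all $r$,
\eqref{weighted} implies
$$
\varphi'(r)\ge N_{1}\sum_{l}le^{\kappa(r)l}|\Pi_{l}z_{r}|
-\|\dot z_{r}\|_{\kappa(r)}\ge-N_{1}K\varphi(r).
$$
As $\varphi(t)\le1$, we get
$\|z_{r}\|_{\kappa_{0}/2}\le\varphi(r)\le e^{K/4}$. By \eqref{distance}
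and \eqref{weighted} with $\kappa=0$, the quantity to be estimated is at
most $NK^{2}e^{K/2}\le Ne^{K}$. \qed

For use in Section \ref{S8} we allow extra information on the boundary
of the ball. Take new independent $\bR^{S}$-valued Wiener processes
$\tilde\zeta^{v}$. For $h\ge0$, add to the observation at each $v$ with
$|v|=R$ the path of $h'X_{v}+\tilde\zeta^{v}_{h'}$, $h'\le h$. Denote
the resulting $\sigma$-field by $\cF^{R,h}_{t}$ and the conditional law
by $\pi^{h}_{t}$. This law is again a Markov field, and
$\pi^{0}_{t}=\pi_{t}$. From now on
$$
\Gamma=\Gamma(j,R,h)=\{o\}\cup
\{u\in B_{R}:\sup_{t\ge0}g_{u}(\pi^{h}_{t})>\theta^{3}\}.
$$

\begin{assumption}\label{sparse}
There are $\theta\in(0,1)$ and $m\ge1$ such that the following holds for
all $j,R,h$. If $\tau\ni o$ is a nonrandom subtree of $B_{R}$ and
$V\subset\tau\setminus\{o\}$ is a nonrandom set of vertices each having
at most $2A$ children in $\tau$, then
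$$
P(V\subset\Gamma)\le(12d)^{-2A|V|}.
$$
\end{assumption}

\begin{theorem}\label{general}
Under Assumption \ref{sparse}, for all $j,R,h$,
\begin{equation}\label{expK}
Ee^{K}\le(12d)^{2A}.
\end{equation}
Moreover, $X=\Phi(U)$ (a.s.) for a measurable $\Phi$ commuting with the
automorphisms. In particular, $X$ is a factor of i.i.d.
\end{theorem}

Proof. Put $\rho=(12d)^{2}$. In a subtree $\tau\ni o$ with $n$ vertices,
at most $n/(2A)$ vertices have more than $2A$ children in $\tau$. Let
$\eta(\tau)$ be the number of the remaining vertices that lie in
$\Gamma\setminus\{o\}$. Then
$$
A|\tau\cap\Gamma|-n\le A+A\eta(\tau)-n/2 .
$$
Write $\rho^{A\eta(\tau)}$ as the product of
$1+(\rho^{A}-1)I_{u\in\Gamma}$ over the relevant vertices and expand.
Assumption \ref{sparse} then gives $E\rho^{A\eta(\tau)}\le2^{n}$. There
are at most $(ed)^{n}$ subtrees of size $n$ containing $o$, so
$$
Ee^{K}\le E\rho^{K}\le\rho^{A}\sum_{n\ge1}(2ed)^{n}(12d)^{-n}
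\le\rho^{A}.
$$
This is \eqref{expK}. Together with Lemma \ref{flow}, it gives
\eqref{moment} whenever $t-s\le\delta$. Theorem \ref{criterion} and
Lemma \ref{reduction} do the rest. \qed

\begin{remark}
For the free Ising model, the regression coefficient of a spin on a
neighboring spin is at most $\tanh J$ in any external field. Hence
$g_{u}\le(d-1)\tanh^{2}J$ for $u\ne o$, and Theorem \ref{general}
applies whenever $(d-1)\tanh^{2}J<1$. This is the interior of the range
conjectured in \cite{NSZ}. We make no claim of priority for this case.
\end{remark}

\section{Proof of Theorem \ref{T1}}\label{S6}

We begin with an estimate for a single edge. Note that it puts no
restriction on $\beta$.

\begin{lemma}\label{edge}
Let $\alpha,\beta$ be probability vectors on $S$ with
$\max\alpha\le\varepsilon\le1/4$. Let $(\xi,\xi')$ have a law
proportional to $\alpha(a)\beta(b)I_{a\ne b}$. If $Ef(\xi)=0$, then
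$$
\Var E\big(f(\xi)\mid\xi'\big)\le15\varepsilon\,E\beta(\xi)f^{2}(\xi).
$$
\end{lemma}

Proof. The normalizing constant is $Z=1-(\alpha,\beta)\in[3/4,1]$, and
$$
P(\xi=b)=\alpha(b)(1-\beta(b))/Z,\qquad P(\xi'=b)\le\beta(b)/Z .
$$
With sums taken over $S$, put
$$
\bar f=\sum\alpha f,\qquad L=\sum\beta(1-\beta)\alpha^{2}f^{2}.
$$
Then $L\le\varepsilon E\beta(\xi)f^{2}(\xi)$. A direct computation gives
$E(f(\xi)\mid\xi')=\bar f-\psi(\xi')$, where
$\psi=\alpha(f-\bar f)/(1-\alpha)$. Expressing the variance through two
independent copies of $\xi'$, we find
\begin{align*}
\Var\psi(\xi')&\le Z^{-2}\sum_{b\ne b'}\beta(b)\beta(b')
\big(\psi^{2}(b)+\psi^{2}(b')\big)\\
&\le4(4/3)^{4}\Big(L+\varepsilon^{2}\bar f^{2}\sum\beta(1-\beta)\Big).
\end{align*}
The condition $Ef(\xi)=0$ means that $\bar f=\sum\beta\alpha f$, so
$\bar f^{2}\le\sum\beta\alpha^{2}f^{2}$. Also
$\sum\beta(1-\beta)\le1-\beta^{2}(b)\le2(1-\beta(b))$ for every $b$.
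Hence $\bar f^{2}\sum\beta(1-\beta)\le2L$, and
$\Var\psi(\xi')\le4(4/3)^{4}(9/8)L\le15L$. \qed

\medskip
We check Assumption \ref{sparse} with $\theta=1/2$. Below, $q$ is
sufficiently large and $N$ denotes absolute constants. By \eqref{range}
and \eqref{A},
\begin{equation}\label{target}
A\le N\ln q,\qquad(12d)^{-2A}\ge\exp(-N\ln^{2}q).
\end{equation}
Set
$$
\varepsilon=8/\ln^{3}q,\qquad\Lambda=\ln^{5/2}q,\qquad
m=\lceil e^{\Lambda}\rceil .
$$

Fix $j,R,h,\tau$, and $V$. We may assume that $|u|<R$ for all $u\in V$,
since otherwise $P(V\subset\Gamma)=0$. Take $u\in V$. For a neighbor $v$
of $u$, call the component of $B_{R}\setminus\{u\}$ containing $v$ the
\emph{branch} of $v$. Let $\beta^{v}_{t}$ be the conditional law of
$X_{v}$ given the observations at time $t$ in this branch. For a set $I$
of neighbors, let $\alpha^{I}_{t}$ be the conditional law of $X_{u}$
given the observations in their branches. Both are continuous
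martingales in $t$, and Bayes' formula gives
\begin{equation}\label{BP}
\alpha^{I}_{t}(c)\propto\prod_{v\in I}\big(1-\beta^{v}_{t}(c)\big).
\end{equation}

Now let $I$ be the set of children of $u$ outside $\tau$. Let
$\Omega_{u}$ be the event that at least one of the following occurs:

\smallskip
(a) $u$ is active;

(b) $\sup_{t}\max_{c}\alpha^{I\setminus\{v\}}_{t}(c)>\varepsilon$ for
some child $v$ of $u$;

(c) $\sum_{v\in I}\sup_{t}\beta^{v}_{t}(c)>\Lambda$ for some color $c$.

\smallskip
\emph{Step 1. If $\Omega_{u}$ does not occur, then $u\notin\Gamma$.}
If $u$ is revealed, then $g_{u}=0$. Suppose that it is untouched. Fix
$t$ and a child $v$ of $u$. Under $\pi^{h}_{t}$ the pair $(X_{u},X_{v})$
has the form considered in Lemma \ref{edge}, with $\beta=\beta^{v}_{t}$
and with $\alpha$ given by \eqref{BP} for the set of all neighbors other
than $v$.

This $\alpha$ is obtained by multiplying
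$\alpha^{I\setminus\{v\}}_{t}$ by at most $2A+1$ factors
$1-\beta^{v'}_{t}$, which come from the parent and from children in
$\tau$, and then normalizing. The product of these factors is at least
$1-\sum_{v'}\beta^{v'}_{t}$. So the normalizing constant is at least
$1-(2A+1)\varepsilon\ge1/2$, and $\max\alpha\le2\varepsilon$. Summing
the estimate of Lemma \ref{edge} over the children, we get
$$
g_{u}(\pi^{h}_{t})\le30\varepsilon\max_{c}\sum_{v\text{ child of }u}
\beta^{v}_{t}(c)\le30\varepsilon(\Lambda+2A)\le1/8=\theta^{3}.
$$

\emph{Step 2. We have $P(\Omega_{u})\le(12d)^{-2A}$.}
Event (a) has probability $1/m\le e^{-\Lambda}$.

For (b) we count unused colors, as is customary in the reconstruction
problem (cf.\ \cite{Sl}, \cite{BVVW}). Let $I'=I\setminus\{v\}$ and let
$L$ be the number of colors not taken by $X$ on $I'$. Given the states
on $I'$ and the observations in their branches, $X_{u}$ is uniform on
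those $L$ colors. Hence
$$
\max_{c}\alpha^{I'}_{t}(c)\le\varepsilon/2+\mu_{t},
$$
where $\mu_{t}$ is the conditional probability of $\{L<2/\varepsilon\}$
given the observations alone. By Doob's inequality,
$$
P\big(\sup_{t}\max_{c}\alpha^{I'}_{t}(c)>\varepsilon\big)
\le(2/\varepsilon)P(L<2/\varepsilon).
$$
Given $X_{u}$, the variable $L-1$ is the number of empty bins when
$|I'|\le d$ balls are thrown independently into $q-1$ bins. By
\eqref{range}, its mean $\bar L$ satisfies
$$
\bar L\ge(q-1)e^{-d/(q-2)}\ge(1/2)\ln^{3}q=4/\varepsilon .
$$
The indicators of empty bins are negatively associated, so their sum
obeys the Chernoff bound $P(L-1\le\bar L/2)\le e^{-\bar L/8}$; see
\cite{DR}. Thus (b) has probability at most
$d\ln^{3}q\,\exp(-(\ln^{3}q)/16)$.

For (c), note that $E\beta^{v}_{t}(c)=1/q$. Doob's inequality gives
$P(\sup_{t}\beta^{v}_{t}(c)>x)\le1/(qx)$, whence
$E\sup_{t}\beta^{v}_{t}(c)\le(1+\ln q)/q$. Conditioning on $X_{u}$
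multiplies the law of the branch by a density not exceeding
$q/(q-1)\le2$. So, given $X_{u}$, the sum in (c) has independent terms
in $[0,1]$ and mean at most $4\ln^{2}q$. Using $e^{x}\le1+2x$ on
$[0,1]$, we see that (c) has probability at most
$q\exp(8\ln^{2}q-\Lambda)$.

Altogether $P(\Omega_{u})\le e^{-\Lambda/2}$, and the claim follows from
\eqref{target}.

\smallskip
\emph{Step 3.} The event $\Omega_{u}$ depends only on $\ell_{u}$ and on
the branches leaving $\tau$ at $u$. These branches are disjoint for
different $u$. Hence the $\Omega_{u}$, $u\in V$, are independent given
the states on $\tau$, with conditional probabilities
$P(\Omega_{u}\mid X_{u})$. By symmetry between colors, these equal
$P(\Omega_{u})$. Steps 1 and 2 now give
$$
P(V\subset\Gamma)\le\prod_{u\in V}P(\Omega_{u})\le(12d)^{-2A|V|}.
$$
Theorem \ref{general} applies. \qed

\section{Proof of Theorem \ref{T2}}\label{S7}

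Here only $o$ and the active vertices will be exceptional. The constant
$e^{2}$, and the use of squared correlations to reach it, appear in the
work of X.~Chen, X.~Yang, Y.~Yin, and X.~Zhang \cite{CYYZ} on spectral
independence on trees. We prove the inequality that we need.

For $\beta\in[0,1]^{d-1}$ set
$$
x_{i}=\lambda\prod_{k\ne i}(1-\beta_{k}),\qquad
G(\beta)=\sum_{i}\beta_{i}\frac{x_{i}}{1+x_{i}} .
$$
We claim that $G<1$ everywhere. If some $\beta_{i}=1$, all other terms
vanish and $G\le\lambda/(1+\lambda)$. Otherwise put
$x=\lambda\prod_{k}(1-\beta_{k})\in(0,e^{2})$, so that
$x_{i}=x/(1-\beta_{i})\ge x$. The function $(1+y)(2-\ln y)$ has
derivative $1-\ln y-1/y\le0$. Therefore
$$
\beta_{i}\frac{x_{i}}{1+x_{i}}=1-\frac{1+x}{1+x_{i}}
\le1-\frac{2-\ln x_{i}}{2-\ln x}=\frac{-\ln(1-\beta_{i})}{2-\ln x}.
$$
Summation gives $G(\beta)\le(\ln\lambda-\ln x)/(2-\ln x)<1$. By
compactness, we can define $\theta\in(0,1)$ by $\theta^{3}=\max G$.

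Let $u$ be untouched with $0<|u|<R$. The law $\pi^{h}_{t}$ is a
hard-core measure on $B_{R}$ with vertex-dependent weights and with
fugacity $\lambda$ at $u$. Let $v_{1},\dots,v_{d-1}$ be the children of
$u$. Let $\beta_{i}$ be the probability that $v_{i}$ is occupied in the
weighted model with $u$ deleted.

The pair $(X_{u},X_{v_{i}})$ is distributed as two independent Bernoulli
variables, with means $\alpha_{i}$ and $\beta_{i}$, conditioned on not
both being one. The ratio $\alpha_{i}/(1-\alpha_{i})$ equals $x_{i}$
times a factor in $[0,1]$ coming from the parent of $u$. If both
variables are nonconstant, their squared correlation is the product of
their odds of being one, namely
$$
\frac{\alpha_{i}(1-\beta_{i})}{1-\alpha_{i}}\cdot
\frac{\beta_{i}(1-\alpha_{i})}{1-\beta_{i}}=\alpha_{i}\beta_{i}.
$$
If one of them is constant, the corresponding term in \eqref{g} is zero.
Hence
$$
g_{u}(\pi^{h}_{t})\le\sum_{i}\alpha_{i}\beta_{i}\le G(\beta)
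\le\theta^{3}.
$$
At revealed vertices and on the boundary, $g_{u}=0$. It follows that
$P(V\subset\Gamma)\le m^{-|V|}$ if $o\notin V$. We take
$m\ge(12d)^{2A}$ and apply Theorem \ref{general}. \qed

\section{Proof of Theorem \ref{T3}}\label{S8}

Sections \ref{S6} and \ref{S7} show that Assumption \ref{sparse} holds.
We first prove that the drift in \eqref{system} is hardly affected by
knowledge of distant states. Let
$\bar\cF^{R}_{t}=\cF^{R}_{t}\vee\sigma(X_{v}:|v|=R)$.

\begin{lemma}\label{boundary}
For every round $j$ and time $t$,
$$
\varepsilon_{R}(j,t):=E\big|E(X_{o}\mid\bar\cF^{R}_{t})
-E(X_{o}\mid\cF^{R}_{t})\big|\to0\qquad\text{as }R\to\infty .
$$
\end{lemma}

Proof. Fix $a\in S$ and set
$$
M_{h}=E(X^{a}_{o}\mid\cF^{R,h}_{t}),\qquad
\bar M=E(X^{a}_{o}\mid\bar\cF^{R}_{t}).
$$
The process $M_{h}$ is a bounded martingale in $h$. The formulas of
Bayes and It\^o show that its bracket has derivative
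$$
\sum_{|v|=R}\sum_{b\in S}\Cov_{\pi^{h}_{t}}(X^{a}_{o},X^{b}_{v})^{2}.
$$
We have $D(o)=0$ and, by \eqref{distance}, $D(v)\ge(R-K)/2$ if $|v|=R$.
By Lemma \ref{covariance}, the last sum is at most
$NK^{2}\theta^{(R-K)_{+}}$. By \eqref{expK}, its expectation is at most
$Ne^{-cR}$, with $N$ and $c>0$ independent of $h$. Thus
$$
E|M_{R^{2}}-M_{0}|^{2}\le NR^{2}e^{-cR}.
$$

Outside an event of probability at most $d^{R}|S|e^{-h/4}$, the largest
coordinate of $hX_{v}+\tilde\zeta^{v}_{h}$ identifies $X_{v}$ for every
$v$ with $|v|=R$. Outside that event $\bar M$ coincides with an
$\cF^{R,h}_{t}$-measurable variable with values in $[0,1]$. Since
$M_{h}=E(\bar M\mid\cF^{R,h}_{t})$, we get
$E|\bar M-M_{h}|^{2}\le d^{R}|S|e^{-h/4}$. Take $h=R^{2}$. \qed

\medskip
\emph{Proof of (i).} Carry out the construction of Section \ref{S3} on
$G_{n}$, conditionally on $G_{n}$, with $X^{n}$ in place of $X$. We
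obtain $\sigma$-fields $\cF^{(n)}_{t}$, processes $w^{(n),v}$, and
labels $U^{n}_{v}=(\ell_{v},w^{(n),v})$. The proof of Lemma
\ref{reduction} (ii) shows that, given $G_{n}$, these labels are i.i.d.\
with the law of $U_{o}$.

Let $v$ be a uniform vertex of $G_{n}$. With probability tending to one,
its ball of radius $R$ is a tree. In that case, let $\mu_{t}$ and
$\bar\mu_{t}$ be computed from the data in this ball by the formulas
that give $E(X_{o}\mid\cF^{R}_{t})$ and $E(X_{o}\mid\bar\cF^{R}_{t})$ on
$\bT$. Otherwise set both equal to zero.

Given the boundary states of such a ball, the interior has the same law
on $G_{n}$ as on $\bT$ and is independent of the exterior. So, when the
ball is a tree,
$E(X^{n}_{v}\mid\cF^{(n)}_{t})=E(\bar\mu_{t}\mid\cF^{(n)}_{t})$. Since
$\mu_{t}$ is $\cF^{(n)}_{t}$-measurable, local convergence implies
$$
\limsup_{n\to\infty}E\big|E(X^{n}_{v}\mid\cF^{(n)}_{t})-\mu_{t}\big|
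\le\lim_{n\to\infty}E|\bar\mu_{t}-\mu_{t}|=\varepsilon_{R}(j,t).
$$
Put $\hat w_{t}=y^{v}_{t}-\int_{0}^{t}\mu_{r}\,dr$, with $\mu$ taken
from round $\ell_{v}$. Then for each $T$
$$
\limsup_{n\to\infty}E\sup_{t\le T}|w^{(n),v}_{t}-\hat w_{t}|
\le\sum_{j=1}^{m}\int_{0}^{T}\varepsilon_{R}(j,t)\,dt .
$$
The right-hand side tends to zero as $R\to\infty$, by Lemma
\ref{boundary} and dominated convergence.

The process $\hat w$ is a function of $(X^{n},\ell,\zeta)$ in the ball
of radius $R$. On $\bT$ the same function gives $w^{R,o}$, which tends
to $w^{o}$. As the degree is fixed, these approximations hold
simultaneously at all vertices within any fixed distance of $v$. It
follows that $(G_{n},X^{n},U^{n})$ converges locally in law to
$(\bT,X,U)$.

By Theorem \ref{general}, $X_{o}$ is a Borel function of $U$. Hence
there is a bounded continuous $\bR^{S}$-valued function $\phi$ of the
labels in some ball about $o$ such that $E|X_{o}-\phi|\le\varepsilon/2$.
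Averaging, we may assume that $\phi$ is invariant under the
automorphisms of this ball. Our rule evaluates $\phi$ at each vertex and
outputs the state of its largest coordinate, breaking ties by a fixed
order on $S$. Where the ball is not a tree, it outputs a fixed state.

Apply the rule to $U^{n}$. This couples its output with $X^{n}$. At a
vertex whose ball is a tree, an error requires $|X^{n}_{v}-\phi|\ge1/2$.
Assertion (i) now follows from Markov's inequality and the convergence
just proved.

\medskip
\emph{Proof of (ii).} We only have to verify local convergence, and we
do so by the standard first moment argument. Use the configuration
model, in which the graph is simple with probability bounded away from
zero. Let $Z_{n}$ be the number of proper $q$-colorings and put
$$
\Sigma=\ln q+(d/2)\ln(1-1/q).
$$
G.~Kemkes, X.~P\'erez-Gim\'enez, and N.~Wormald \cite{KPW} consider the
number $Y_{n}\le Z_{n}$ of colorings with equal color classes, for which
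$EY_{n}=e^{n\Sigma+o(n)}$. For $d<2(q-1)\ln(q-1)$ and $n$ divisible by
$2q$, they verify the hypotheses of the small subgraph conditioning
theorem. By that theorem (see \cite{Ja}), conditionally on simplicity,
$Y_{n}/EY_{n}$ converges in law to a strictly positive variable. In
particular, for every $c>0$, in the random regular graph
\begin{equation}\label{lower}
P\big(Z_{n}\ge e^{n(\Sigma-c)}\big)\to1 .
\end{equation}

Classify proper colorings by the empirical law $\omega$ of the pair of
colors on a directed edge, and let $\bar\omega$ be its marginal. There
are polynomially many classes. By Stirling's formula, uniformly in
$\omega$, the expected number of colorings in class $\omega$ is
$\exp(n\Sigma(\omega)+o(n))$, where
$$
\Sigma(\omega)=-\sum_{a}\bar\omega(a)\ln\bar\omega(a)
-\frac d2\sum_{a,b}\omega(a,b)
\ln\frac{\omega(a,b)}{\bar\omega(a)\bar\omega(b)} .
$$
Since $\omega$ vanishes on the diagonal, Jensen's inequality bounds the
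last sum from below by $-\ln(1-|\bar\omega|^{2})$. Hence
$\Sigma(\omega)\le\Sigma$, with equality only when $\omega$ is uniform
off the diagonal.

Fix a coloring of the vertices and condition on its class being
$\omega$, with $\omega$ close to uniform. The pairing can then be
generated by ordering the half-edges of each color uniformly at random,
cutting each list into blocks of the sizes prescribed by $\omega$, and
matching corresponding blocks in order. Exploring a ball edge by edge
shows that the mean empirical law of colored $R$-balls is within $o(1)$
of the law of the chain on $B_{R}$ with edge marginal $\omega$. A
transposition in one of the lists changes a bounded number of balls. By
Azuma's inequality for permutations, any fixed deviation from the mean
has exponentially small probability.

Consequently, for all $R$ and $\varepsilon>0$ there is $c>0$ with the
following property. For large $n$, the expected number of colorings
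whose empirical law of $R$-balls is at distance greater than
$\varepsilon$ from the law of $(B_{R},X)$ is at most
$e^{n(\Sigma-3c)}$. By Markov's inequality and \eqref{lower}, with
probability tending to one these colorings make up at most a fraction
$e^{-cn}$ of all colorings. This is the required local convergence. \qed

\end{document}
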